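# Logarithmic Corrections to the Continuum Limit of PageRank in the Plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** Continuum limits for PageRank are known on directed geometric graphs whose degrees grow with the number of vertices. We study a planar graph of bounded degree, the square grid of mesh $h$ with independent random directed weights. The disorder is small, but it stays fixed as $h\to0$. We show that the limit has three logarithmic anomalies. First, a directional preference is screened by a factor $\log(1/h)$, as predicted by Fisher and by Derrida and Luck, so the Einstein relation fails. Second, PageRank has Gaussian fluctuations of order $(\log(1/h))^{-1/2}$. Without teleportation they converge to a Gaussian free field whose amplitude does not depend on the law of the weights. Third, the PageRank of a single vertex is log-normal, its logarithm having mean $-\log\log(1/h)$ and variance $2\log\log(1/h)$. In particular, the environment seen by the random surfer has no absolutely continuous invariant probability measure. The proofs use a renormalization scheme whose coarse-graining map is PageRank itself.

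## 1 Introduction

PageRank scores the vertices of a directed graph by the stationary law of a surfer who follows random links and occasionally teleports. When the graph discretizes a continuous space, a continuum limit explains what the score measures. Yuan, Calder and Osting [18] proved such a limit for random directed geometric graphs with $n$ points and bandwidth $h$. When $nh^{d+2}\gg\log n$, the PageRank vector converges uniformly, with an explicit rate, to the solution of a reaction-advection-diffusion equation. The advection field is the directional preference of the edges. Related results for the stationary distribution appear in [14].

These proofs rest on pointwise consistency of the graph operator, which needs degrees that grow like a power of $n$. Graphs used in practice are much sparser. For sparse undirected graphs, homogenization can replace consistency [2]. On a directed graph of bounded degree the surfer is a non-reversible random walk in a random environment, and there is no energy to work with. In dimension $d\ge3$, Bricmont and Kupiainen [8] proved that small isotropic disorder is averaged out; see also [6, 17].

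The plane is critical, because the disorder does not contract to leading order. The difficulty is discussed in [3, 5]. Formal expansions by Derrida and Luck [11] and Fisher [12] predict that the effective disorder at scale $L$ decays like $1/\log L$, and that the response to a small force is reduced by the same factor; see the review [7]. Logarithmic corrections have been proved for a different planar model, an incompressible drift with long-range correlations [1, 9], where the invariant measure is known in advance. For balanced environments there is an absolutely continuous invariant measure [15], and the Einstein relation holds [13]. For planar Dirichlet environments, Perrel and Sabot [16] use an exact identity to exclude such a measure, conditionally on recurrence. Log-normal laws are familiar from marginal models in which the disorder vanishes with the mesh [10].

In this paper we prove the predicted logarithmic laws at fixed disorder and determine their consequences for PageRank. We find the scaling at which an advection term survives, the exact order and law of the fluctuations, and the law of the PageRank of one vertex. All three differ from the dense regime.

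The general plan of the renormalization comes from [8]. We take the use of Hölder norms from [17], the separation of one bad region from several from [6], and the diagrams of Section 4.4 from [11, 12]. Deriving Harnack inequalities from circuits is a standard planar device, used for directed graphs in [4]. Two further ideas keep the proof short. Traps are controlled by a separate regularity theory, which needs only rough closeness to Brownian motion. The critical terms are isolated by comparing two coarse-grainings of the same kernel, so that all short-distance contributions cancel.

## 2 Setup and main results

### 2.1 The random directed grid

Let $\vartheta=(\vartheta(e))$, indexed by $e\in\{\pm e_1,\pm e_2\}$, be a random vector with entries in $[-1,1]$ and sum zero. We assume that its law is invariant under the symmetries of the square, and that $\vartheta(e_1)-\vartheta(-e_1)$ is not almost surely zero. Each vertex $x$ carries an independent copy $\vartheta_x$. For $0<\varepsilon\le1/8$ put
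$$\omega(x,e)=\tfrac14+\varepsilon\vartheta_x(e),\qquad g_0=16\varepsilon^2\,\mathbb E\big(\vartheta(e_1)-\vartheta(-e_1)\big)^2 .$$

Let $1/h$ be an integer and $X_h=h\mathbb Z^2/\mathbb Z^2\subset\mathbb T^2$. Given a smooth vector field $b$ on $\mathbb T^2$ and a small $F\ge0$, the surfer steps from $x$ to $x+he$ with probability
$$\omega_h(x,x+he)=\omega(x,e)+\tfrac F8\,b(x)\cdot e .$$
Let $v>0$ be a smooth teleportation density and $\alpha$ the teleportation probability. The PageRank vector $u_h$ is defined by
$$u_h(x)-(1-\alpha)\sum_yu_h(y)\omega_h(y,x)=\alpha v(x),\qquad\sum_xu_h(x)=\sum_xv(x).$$
We keep $\gamma=(1-\alpha)h^2/(4\alpha)\in(0,\infty]$ fixed. The value $\gamma=\infty$ means $\alpha=0$, and gives the stationary distribution.

### 2.2 Main results

There is $\varepsilon_0>0$, depending only on the law of $\vartheta$, such that the following results hold for every fixed $\varepsilon\in(0,\varepsilon_0]$ as $h\to0$.

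**Theorem 2.1 (Screened advection).** *There are constants $D,\mu\in(0,\infty)$, depending only on the law of $\omega$, with the following property. If*
$$\frac F{h\log(1/h)}\to\tau\in[0,\infty),$$
*then $h^2\sum_xu_h(x)\phi(x)\to\int u\phi$ in probability for every continuous $\phi$, where*
$$\gamma^{-1}(u-v)+\mu\tau\operatorname{div}(bu)-D\Delta u=0\ \text{ on }\mathbb T^2,\qquad\int u=\int v.\tag{2.1}$$
*Moreover $D\to1$ and $\mu g_0\to4\pi$ as $\varepsilon\to0$.*

**Remark 2.2.** The scaling that produces advection in [18], and here when $\varepsilon=0$, is $F\asymp h$. For $\varepsilon>0$ it gives $\tau=0$, and the limit does not see $b$.

**Theorem 2.3 (Universal fluctuations).** *Let $F=0$. The Fourier coefficients of $\sqrt{\log(1/h)}\,(u_h-\mathbb Eu_h)$ converge jointly in law to those of the solution $\psi$ of*
$$\gamma^{-1}\psi-D\Delta\psi=\sqrt{4\pi}\,D\operatorname{div}(u\mathcal W),\qquad\int\psi=0,$$
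*where $\mathcal W$ is a standard $\mathbb R^2$-valued white noise on $\mathbb T^2$.*

**Remark 2.4.** For $\gamma=\infty$ and $\int v=1$, the limit is the Gaussian free field with covariance $4\pi(-\Delta)^{-1}$, whatever $\varepsilon$ and $\vartheta$ are. The theorem also shows that no deterministic function approximates $u_h$, even weakly, at a rate better than $(\log(1/h))^{-1/2}$.

**Theorem 2.5 (Log-normal law).** *Let $F=0$. For any vertices $x_h\in X_h$,*
$$\frac{\log u_h(x_h)+\log\log(1/h)}{\sqrt{2\log\log(1/h)}}\ \Longrightarrow\ \mathcal N(0,1).$$

Thus $u_h(x_h)\to0$ in probability, although the local averages of $u_h$ converge to $u>0$. Asymptotically, all of the PageRank sits on a vanishing fraction of the vertices.

**Corollary 2.6.** *For the walk with transition probabilities $\omega$ on $\mathbb Z^2$, the environment seen from the walker has no invariant probability measure that is absolutely continuous with respect to $\mathbb P$.*

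### 2.3 Outline

Section 3 develops the regularity theory. Section 4 carries out the renormalization. Section 5 proves the results above.

## 3 Regularity from Brownian behaviour

Until Section 5 the environment lives on $\mathbb Z^2$ and $F=0$. Let $P_x$ be the law of the walk $X_t$ with generator
$$\mathcal Lf(x)=4\sum_e\omega(x,e)\big(f(x+e)-f(x)\big).$$
Let $T_L$ be an independent exponential time of mean $L^2$, and let $R_L=(I-L^2\mathcal L)^{-1}$. The row $R_L(x,\cdot)$ is the law of $X_{T_L}$, which is PageRank with teleportation to $x$. For $M\ge1$, with $\theta=M^{-2}$ and $\rho=\rho_M=1-\theta$,
$$R_{ML}=\theta\sum_{k\ge0}\rho^kR_L^{k+1}=(\theta+\rho R_{ML})R_L=R_L(\theta+\rho R_{ML}).\tag{3.1}$$
A *scale* is a power of two. We write $\|\cdot\|$ for the $\ell^1$ norm of a signed measure and $\|\cdot\|_p$ for the $L^p(\mathbb P)$ norm.

**Definition 3.1.** A scale $\ell$ is *$\eta$-Brownian* if, for some $D'\in[1/2,2]$, the following holds with $\mathbb P$-probability at least $1-\eta$. For every $|x|\le\ell/\eta$, the process $\ell^{-1}(X_{\ell^2t}-x)$ under $P_x$ can be coupled with a Brownian motion of generator $D'\Delta$ so that, with probability $1-\eta$, they stay within $\eta$ up to time $1/\eta$. If this holds for every environment, the scale is *surely $\eta$-Brownian*.

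Let $\Lambda_\ell(z)$ be the least constant such that every $w$ with $|w|\le1$ and $|\mathcal Lw|\le2\ell^{-2}$ on $B(z,4\ell)$ satisfies
$$|w(x)-w(y)|\le\Lambda_\ell(z)\,(|x-y|/\ell)^{\beta_0}\quad\text{on }B(z,2\ell).$$
Here $\beta_0\in(0,1)$ is an absolute constant fixed in the next proof. The definition applies to $w=R_\ell f$ with $|f|\le1$, so it bounds $\|R_\ell(x,\cdot)-R_\ell(y,\cdot)\|$.

**Proposition 3.2.** *For every large $q$ there is $\eta>0$ with the following property. Let $\ell_0\ge1/\eta$. Suppose that the scales in $[\ell_0,2^8\ell_0]$ are surely $\eta$-Brownian, and that those in $[\ell_0,L]$ are $\eta$-Brownian. Then, with $C=C(q,\ell_0)$,*
$$\mathbb E\max_{|x|\le L}P_x\Big(\sup_{t\le T_L}|X_t-x|\ge sL\Big)\le Ce^{-cs},\qquad\max_{\ell\le L}\|\Lambda_\ell(0)\|_q\le C.\tag{3.2}$$

*Proof.* Squares $S$ are dyadic squares of lattice sites, and $kS$ is the concentric dilate. Statements said to hold "with probability $1-\eta$" follow from the corresponding properties of Brownian motion, once $\eta$ is small.

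*Step 1: displacement.* Call a square $S$ of side $L$ slow if, from each of its sites, $T_L$ precedes the exit from $3S$ with probability at least $c_1$. This depends on $\omega$ in $3S$, and holds with probability $1-\eta$.

A self-avoiding path of $n$ squares, half of which are not slow, contains $n/18$ such squares with disjoint triples. So, outside an event of probability $C8^n\eta^{n/18}$, every such path starting near the origin contains $n/2$ slow squares. Take $n=cs$. A walk that travels distance $sL$ then makes $c's$ successive passages from a slow square $S$ out of $3S$. Since $T_L$ is memoryless, the first bound follows.

*Step 2: crossing costs.* Let $e^{-H(S)}$ be the minimum, over $x\in S$ and the four neighbours $S'$ of $S$, of the probability of hitting $S'$ before leaving $3S$. With probability $1-\eta$ we have $H(S)\le C_0$. We claim that for any given $s$, and $\eta$ small enough,
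$$\mathbb Ee^{sH(S)}\le2e^{sC_0}\quad\text{for all sides in }[\ell_0,L].\tag{3.3}$$

This holds for the first eight sides by assumption. Let $\hat S$ consist of $256\times256$ small squares, and fix a starting site in it and a target neighbour. For $1\le j\le64$, take the ring of small squares at sup-distance $j$ from the starting square. Add a straight row from this ring to the target, at lateral offset $j$ towards the middle of $\hat S$.

The walk hits the ring almost surely, and can then be led through this set to the target. Each small square belongs to at most two of the 64 sets. Choosing the cheapest gives $H(\hat S)\le\frac1{32}\sum_{S\subset3\hat S}H(S)$. The terms split into nine independent families, so Hölder's inequality gives $\mathbb Ee^{2sH(\hat S)}\le(\mathbb Ee^{sH(S)})^{256^2}$. Finally,
$$\mathbb Ee^{sH(\hat S)}\le e^{sC_0}+\eta^{1/2}\big(\mathbb Ee^{2sH(\hat S)}\big)^{1/2},$$
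and (3.3) follows by induction.

*Step 3: occupation times.* For $S$ of side $\ell$, let $\ell^2t(S)$ be the largest expected time spent in $S$ before leaving $9S$. Let $\hat S\supset S$ have side $M_0\ell$, where $M_0=M_0(q)$ is a large scale. Let $1/N(S)$ be the smallest of the following probabilities:

- from a site of $9\hat S\setminus9S$, to leave $9\hat S$ before hitting $3S$;
- from a site of $5\hat S$, to hit $5S$ before leaving $9\hat S$.

With probability $1-\eta$ we have $t(S)\le C_1$ and $N(S)\le C_1\log M_0$. We always have $N(S)\le\exp\sum_{S'\subset9\hat S}H(S')$. By (3.3), $\|N(S)\|_{3q}\le2C_1\log M_0\le M_0^{1/q}$ for small $\eta$. Counting excursions from $S$ out of $9S$ gives
$$t(\hat S)\le M_0^{-2}\sum_{S\subset\hat S}N(S)t(S).$$

Let $n(S)$ count the squares $S'\subset\hat S$ with $9S'\cap3S=\emptyset$ and $t(S')>C_1$. Put
$$W(S)=M_0^{-2}N(S)(121+n(S)),\qquad U(\hat S)=C_1M_0^{-2}\sum_{S\subset\hat S}N(S).$$
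For any $S$, at most $121+n(S)$ squares have $t>C_1$. Hence
$$t(\hat S)\le U(\hat S)+\max_{S\subset\hat S}W(S)t(S).$$
Since $\mathbb P(n(S)\ne0)\le M_0^2\eta$, we have $\|W(S)\|_{3q}\le1/(2M_0)$.

Both $N(S)$ and $W(S)$ depend only on $\omega$ in $9\hat S\setminus3S$. Along a nested chain $S_0\supset S_1\supset\cdots\supset S_k$ of ratio $M_0$, the factors with even index are therefore independent, and so are those with odd index. Hölder's inequality gives
$$\|N(S_1)\cdots N(S_k)\|_q\le M_0^{k/q},\qquad\|W(S_1)\cdots W(S_k)U(S_k)\|_q\le C(2M_0)^{-k}.\tag{3.4}$$
Iterate the bound on $t$ down to sides below $M_0\ell_0$, where $t\le C$ by ellipticity. The maximum over chains costs $M_0^{2k/q}$, so $\|t(S)\|_q\le C$. The largest expected exit time from a ball of radius $\ell\le L$ thus has $L^q$ norm at most $C\ell^2$.

*Step 4: oscillation.* Let $\partial=\{3\ell\le|x-z|<3\ell+1\}$. Call $(z,\ell)$ *circled* if the following has probability at least $c_2$ from every site of $\partial$: by time $\ell^2$, and before leaving $\{\ell<|x-z|<4\ell\}$, the trace of the walk meets every lattice path from $B(z,\ell)$ to $\partial$. Brownian motion can follow a fixed self-crossing loop, so this holds with probability $1-\eta$ for an absolute $c_2$. These events are independent along the scales $8^j\ell$.

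Let $(z,\ell)$ be circled and let $0\le w\le1$ be harmonic in $B(z,8\ell)$. Let $x_+$ maximize $w$ over $B(z,\ell)$. By the maximum principle, $w\ge w(x_+)$ on a path from $x_+$ to $\partial$. Optional stopping gives $w\ge c_2w(x_+)$ on $B(z,\ell)$. So the oscillation there is at most $1-c_2$.

Now let $w$ be as in the definition of $\Lambda_\ell$, and compare it with its harmonic replacement in $B(z,8^{-n}\ell)$. By Step 3 and independence, its oscillation on $B(z,64^{-n}\ell)$ is bounded by a variable of $L^q$ norm at most $C(1-c_2/2)^n+C64^{-n}$. A maximum over a net of centres costs $C64^{2n/q}$. Summing over $n$ proves the second bound for a small absolute $\beta_0$. ∎

## 4 Renormalization

### 4.1 The effective coefficients

At scale $L$ we measure lengths in units of $L$. The lattice becomes $L^{-1}\mathbb Z^2$, and $\int dx$ means $L^{-2}\sum_x$. For stationary fields put
$$\langle Y,Y'\rangle_\zeta=\int\operatorname{Cov}(Y(0),Y'(x))e^{-i\zeta\cdot x}dx,\qquad\langle Y,Y'\rangle=\langle Y,Y'\rangle_0,$$
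with the covariance taken bilinear. Let $[f]_\beta$ be the Hölder seminorm and $\Theta_wf=f(\cdot+w)$. For a signed measure $\pi$, put
$$\|\pi\|_{(M)}=\sup\{\pi f:\ |f|\le1,\ [f]_\beta\le M^{-\beta}\}.$$

The drift $V_L(x)=\sum_yR_L(x,y)(y-x)$ is centred by symmetry. Write $V_L^1$ for its first coordinate, and define
$$\lambda_L=\|(R_L-\mathbb ER_L)(0,\cdot)\|_{(1)},\qquad D_L=\tfrac14\mathbb E\sum_yR_L(0,y)|y|^2,$$
$$g_L=\langle V_L^1,V_L^1\rangle,\qquad\kappa_L(w)=\langle V_L^1,(R_L-\mathbb ER_L)\Theta_wV_L^1\rangle.$$

Let $R_L^F$ be the resolvent for the weights $\omega(x,e)+\frac F8e_1\cdot e$, and let $\dot R_L=L^{-1}\partial_FR_L^F|_{F=0}$. Define
$$\chi_L=\mathbb E\sum_y\dot R_L(0,y)y_1,\qquad j_L=\|\mathbb E\dot R_L(0,\cdot)\|_{(1)},\qquad\dot\lambda_L=\|(\dot R_L-\mathbb E\dot R_L)(0,\cdot)\|_{(1)}.$$
Thus $D_L$, $g_L$ and $\chi_L$ are the effective diffusivity, disorder and mobility.

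The likelihood ratio of a path is a product of factors $1+O(F)$, one for each jump, with conditional mean one. Hence $\dot R_Lf(x)=E_x[f(X_{T_L})\mathcal M]$ with $E_x\mathcal M^2\le C$, and for $FL\le c$,
$$\|\dot R_L(x,\cdot)\|\le C,\qquad\|(R_L^F-R_L-FL\dot R_L)(x,\cdot)\|\le C(FL)^2.\tag{4.1}$$
In the same way, changing all weights by at most $s$ changes the law of the path up to $T_L$ by at most $CsL$.

We fix constants in the following order. Let $A\ge400/\beta_0$ be a large absolute constant, $a=10^{-3}$ and $\beta=a^2/(100A)$. Next choose $\nu$ small, $p=1000A/\nu$, and $q$ much larger than $p/\nu$. Then choose $\eta$ by Proposition 3.2, then large scales $\ell_0$ and $L_0$, and finally $\varepsilon_0$. Put
$$\delta=\delta_L=\Big(\frac1{g_0}+\frac{\log L}{4\pi}\Big)^{-1/2},\quad K=\delta^{-\nu},\quad r=\delta^A,\quad\bar\delta=r^{-\beta}\delta^{1-\beta},\quad\bar\chi=\frac{\delta^2}{g_0}.$$
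Note that $\bar\delta\le\delta^{1-a^2/50}$ and $\delta^2\le\bar\chi\le1$.

The symbols $\lesssim$ and $\tilde O$ hide a factor $K^C$, where $C$ does not depend on $\nu,p,q$. They absorb constants and powers of $\log(1/\delta)$. We take $\nu$ so small that these factors are less than $\delta^{-a^2\beta/100}$.

**Theorem 4.1.** *For $\varepsilon\le\varepsilon_0$ and every scale $L\ge L_0$:*

- **(H1)** $\|\lambda_L\|_{20p}\le\delta^{1-\beta}$;
- **(H2)** $\|\kappa_L\|_\infty\le\delta^{4-a/2}+\delta^{5/2}L^{-1/2}$;
- **(H3)** $j_L\le\bar\chi\delta^{-a^2}$ *and* $\|\dot\lambda_L\|_p\le\bar\chi\delta^{1-a/2}$;
- **(H4)** $D_L$, $g_L/\delta^2$ *and* $\chi_L/\bar\chi$ *lie in* $[1/2,2]$.

*As $L\to\infty$, for some $c>0$,*
$$D_L\to D,\qquad g_L=\frac{4\pi D^2}{\log L}\big(1+O((\log L)^{-c})\big),\qquad\chi_L\log L\to\mu.\tag{4.2}$$
*Here $D\to1$ and $\mu g_0\to4\pi$ as $\varepsilon\to0$.*

In Sections 4.2–4.4 we assume (H1)–(H4) at $L$, and (3.2) at every scale that occurs. The ratio $M\le\delta^{-3a}$ is a power of two. We put $\sigma=\|\lambda_L\|_{20p}+\delta^{10}$ and $\dot\sigma=\|\dot\lambda_L\|_p+\delta^{10}$.

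### 4.2 A finite range model

Let $R=R_L$, and let $R^\circ(x,\cdot)$ be the law of the walk stopped at $T_L$ or on leaving $B(x,K/2)$. Let $\Pi$ average over the lattice square $|y-x|_\infty\le r$. Define
$$Q=R^\circ\Pi,\quad\bar Q=\mathbb EQ,\quad\xi=Q-\bar Q,\qquad\dot Q=\dot R^\circ\Pi,\quad J=\mathbb E\dot Q,\quad\dot\xi=\dot Q-J,$$
$$G=(I-\rho Q)^{-1},\quad\bar G=(I-\rho\bar Q)^{-1},\quad Q_M=\theta GQ,\quad\dot Q_M=M^{-1}\theta G\dot QG.$$
Let $V$ be the drift of $Q$. Row $x$ of $Q$ and of $\dot Q$ is supported in $B(x,K)$. It is also *local*, meaning that it depends only on $\omega$ in $B(x,K/2)$.

Define $\lambda(x)$ and $\dot\lambda(x)$ like $\lambda_L$ and $\dot\lambda_L$, using row $x$ of $R^\circ$ and $\dot R^\circ$. The average $\Pi$ does not increase $[f]_\beta$, and $[\Pi f]_\beta\le Cr^{-\beta}\sup|f|$. Therefore
$$|\xi f(x)|\le K\lambda(x)[f]_{\beta,B(x,K)},\qquad\|\xi(x,\cdot)\|\le Cr^{-\beta}\lambda(x),\tag{4.3}$$
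and the same holds for $\dot\xi$.

Let $\mathcal E$ be the event that, throughout $B(0,\delta^{-2})$:

- the walk from $x$ leaves $B(x,K/2)$ before $T_L$ with probability at most $\delta^{200}$;
- for each scale $\ell\in[rL,ML]$, we have $\Lambda_\ell\le K$ at the points of the dyadic grid of that scale.

By (3.2), $\mathbb P(\mathcal E^c)\le\delta^{1000p}$.

**Lemma 4.2.** *On $\mathcal E$, the rows with $|x|\le\delta^{-2}/2$ of $Q_M-R_{ML}\Pi$ and $\dot Q_M-\dot R_{ML}\Pi$ have norm at most $\delta^{90}$. Replacing $(R_{ML},\dot R_{ML})$ by $(Q_M,\dot Q_M)$ changes each of the seven quantities of Section 4.1 by at most $\delta^{10}$, in $L^{20p}$ for the random ones. For $s\ge1$,*
$$\Big\|\max_{|x|\le s}\lambda(x)\Big\|_{20p}\lesssim s^{2/p}\sigma,\qquad\Big\|\max_{|x|\le s}\dot\lambda(x)\Big\|_p\lesssim s^{2/p}\dot\sigma.\tag{4.4}$$

*Proof.* On $\mathcal E$, the rows of $R-R^\circ$ and $\dot R-\dot R^\circ$ have norm $O(\delta^{100})$, the latter by Cauchy–Schwarz. Rows of $R$ at distance at most $2r$ differ by $O(\delta^{100})$. So do rows of $\dot R$. To see this, differentiate the last identity in (3.1) with lower scale $\ell\asymp\sqrt r\,L$. By (4.1), the difference is at most $C\sqrt r+CKr^{\beta_0/2}$. If $2rL<1$ there is nothing to prove. Now use
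$$R^{k+1}\Pi-Q^{k+1}=\sum_{i<k}Q^i(R-Q)R^{k-i}\Pi+Q^k(R-R^\circ)\Pi,$$
$$(R-Q)R=(R-R^\circ)R+R^\circ(I-\Pi)R,$$
and the derivatives of these identities in $F$. Terms with $k>\delta^{-1/2}$ have negligible weight $\rho^k$. This proves the first claim.

By (3.2) for $R_{ML}$, and by finite range for $Q_M$, all four kernels are localized. Discarding paths that travel farther than $s$ changes the rows in a unit ball by at most $Ce^{-cs\delta^{1/2}}$ in mean. The remaining part depends only on $\omega$ within distance $s+K$.

Each of $g$ and $\kappa$ is an integral of joint moments of at most three centred factors. Such a moment vanishes if one factor is independent of the others. So, at a cost $\delta^{100}$, we can cut all jumps, and the variables $x$ and $w$, at length $\delta^{-1}$. On $\mathcal E$, the drifts then agree up to $\delta^{80}$ and vary by at most $\delta^{80}$ over distance $2r$. Off $\mathcal E$, all integrands are $O(\delta^{-3})$. This proves the second claim.

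For (4.4), the continuity of the rows reduces the maximum over a unit ball to a net of $Cr^{-2}$ points, and $r^{-2/p}\le K$. ∎

We will use two consequences repeatedly.

*Sums of local fields.* For a centred local field $Y$, the Marcinkiewicz–Zygmund inequality, applied to independent families of squares of side $K$, gives
$$\Big\|\int Y\Big\|_{p'}\lesssim\Big(\int\|Y(x)\|_{p'}^2dx\Big)^{1/2},\qquad2\le p'\le20p.\tag{4.5}$$

*The crude bound.* A product of $n$ kernels among $Q,\bar Q,\xi$, applied to $V$, has range of dependence $C(n+1)K$. By (4.3) and (4.4), the mean of such a field, or a bracket of two, is $\tilde O((n+1)^3\bar\delta^i)$. Here $i$ counts the factors $\xi$ and $V$. In every use below, summing the series for $G$ and $\bar G$ gives $\tilde O(M^{30}\bar\delta^i)$.

Write $\bar Q^k(y,z)=L^{-2}\mathsf p_k(z-y)$ and $\hat Q(\zeta)=\sum_y\bar Q(0,y)e^{i\zeta\cdot y}$. Integrals in $\zeta$ are over $[-\pi L,\pi L]^2$, with measure $d\zeta/(2\pi)^2$.

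**Lemma 4.3.** *We have $|\hat Q(\zeta)|\le(1+|\zeta|^2)^{-c}$. There is a constant $k_1$ such that, for $k\ge k_1$ and $i\le3$,*
$$|\nabla^i\mathsf p_k(x)|\le Ck^{-i/2}\Psi_k(x),\qquad\Psi_k(x):=k^{-1}(1+|x|/\sqrt k)^{-4},$$
$$\int\hat Q^k|\zeta|^2=\frac{1+O(k^{-1}+\delta^{10})}{4\pi D_L^2k^2},\qquad\int|\hat Q|^k|\zeta|^3\le Ck^{-5/2}.\tag{4.6}$$
*Here $\nabla$ is the lattice gradient.*

*Proof.* By (3.2), $\bar Q$ has a bounded exponential moment, and $\|\bar Q(0,\cdot)-\bar Q(y,\cdot)\|\le C|y|^{\beta_0}$. The stopping contributes at most $Ce^{-cK}|y|/r$ to this difference. Choosing $y$ with $|y|\le C/|\zeta|$ and $|1-e^{i\zeta\cdot y}|\ge1$ gives $|\hat Q(\zeta)|\le C|\zeta|^{-\beta_0}$.

Characteristic functions satisfy $1-|\hat Q(2\zeta)|^2\le4(1-|\hat Q(\zeta)|^2)$. As $L_0$ is large, this extends the decay to the stated bound. By symmetry, $\hat Q=1-(D_L+O(\delta^{10}))|\zeta|^2+O(|\zeta|^4)$, which gives (4.6). Fourier inversion, with four integrations by parts, gives the pointwise bounds. ∎

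Let $\pi$ have mass zero, first moment $\pi x$, and support in a ball of radius $\lesssim1$. For any ball $B$ of radius $\lesssim1$ and all $k\ge0$, Taylor's formula now gives
$$|\pi\bar Q^k|(B)\lesssim\frac{\|\pi\|}{(k+1)^{3/2}},\qquad\|\pi\bar Q^k\|\lesssim\frac{|\pi x|}{(k+1)^{1/2}}+\frac{\|\pi\|}{k+1}.\tag{4.7}$$

### 4.3 Contraction estimates

**Lemma 4.4.** *Let $(\xi',s,p')$ be $(\xi,\sigma,20p)$ or $(\dot\xi,\dot\sigma,p)$. Let $V'$ be the drift of $\xi'$, and $g'=\sum_i\langle V'^i,V'^i\rangle\lesssim s^2$. Then*
$$\big\|\,\|\theta\bar G\xi'\bar G(0,\cdot)\|_{(M)}\big\|_{p'}\lesssim\sqrt{g'}+M^{-\beta/16}s .$$

*Proof.* The kernel is $\theta\sum_{k,l}\rho^{k+l}\bar Q^l\xi'\bar Q^k$. Put $k_0=K^8M^{\beta/2}$. By (4.3), each $\bar Q^l\xi'\bar Q^k$ contributes $\tilde O(M^{-\beta}s)$. The terms with $\min(k,l)<k_0$ have total weight $O(k_0)$, which is acceptable.

We bound the other terms in total variation. Row $0$ of $\bar Q^l\xi'\bar Q^k$ has density
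$$\pi(z)=\int\mathsf p_l(y)\sum_w\xi'(y,w)\mathsf p_k(z-w)\,dy.$$
The envelope $E_z(y)=k^{-1/2}\Psi_l(y)\Psi_k(z-y)$ varies by a bounded factor over distance $\sqrt{k_0}$. Tile the plane by squares $S$ of side $k_0^{1/4}$ and centre $y_S$, separated by corridors of width $2K$. By Taylor's formula and (4.3),
$$\pi(z)=\sum_Sc_S\cdot\int_SV'+\int Y,\qquad c_S=-\mathsf p_l(y_S)\nabla\mathsf p_k(z-y_S).$$
Here $Y$ is centred and local. Its $L^{p'}$ norm is $\tilde O(sE_z)$ on the corridors and $\tilde O(k_0^{-1/4}sE_z)$ on the squares.

The integrals $\int_SV'$ are independent. They have second moment $|S|(g'+\tilde O(k_0^{-1/4}s^2))$ and $L^{p'}$ norm $\tilde O(|S|^{1/2}s)$. Also
$$\sum_S|S||c_S|^2\le C\|E_z\|_{L^2}^2,\qquad\max_S|S||c_S|^2\le Ck_0^{-1/2}\|E_z\|_{L^2}^2.$$
Rosenthal's inequality and (4.5) give
$$\|\pi(z)\|_{p'}\lesssim(\sqrt{g'}+k_0^{-1/8}s)\|E_z\|_{L^2}.$$
Cauchy–Schwarz with weight $(1+|z|/\sqrt{k+l})^3$ gives $\int\|E_z\|_{L^2}dz\le Ck^{-1/2}(k^{-1/2}+l^{-1/2})$. The sum of this against $\theta\rho^{k+l}$ is $O(1+\log M)$. ∎

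**Proposition 4.5.** *We have*
$$\|\lambda_{ML}\|_{20p}\lesssim\delta+M^{-\beta/16}\sigma,\qquad\|\kappa_{ML}\|_\infty\lesssim M^{-1}\|\kappa_L\|_\infty+M^{30}\bar\delta^4,$$
$$\|\dot\lambda_{ML}\|_p\lesssim M^{-1}\dot\sigma+M^3\bar\chi\delta^{1-2a^2},\qquad j_{ML}\lesssim\bar\chi+M^{-1}r^{-\beta}j_L .$$

*Proof.* By Lemma 4.2 we may work with $Q_M$ and $\dot Q_M$.

*The bound on $\lambda$.* Let $|f|\le1$ and $[f]_\beta\le M^{-\beta}$. The function $w=Q_Mf-\theta\bar G\bar Qf$ satisfies
$$w=\theta G\xi\bar Gf=\theta\bar G\xi\bar Gf+\rho\bar G\xi w.$$
Lemma 4.4 handles the first term on the right. For the second, work on $\mathcal E$, and let $\lambda^*=\lambda(y_*)$ be the maximum of $\lambda$ over $B(0,3\delta^{-1})$. We omit additive errors $\delta^{10}$, including those from sites $y$ outside $B(0,\delta^{-1})$.

Suppose $|y-y_*|\le3K$. On $\mathcal E$, both $R_{ML}\Pi f$ and $\theta\bar G\bar Qf$ have Hölder seminorm $\tilde O(M^{-\beta})$ near $y$. So $|\xi w(y)|\lesssim M^{-\beta}\lambda^*$. Lemma 4.3 gives $\bar G(0,B(y_*,3K))\lesssim1$.

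For the other sites, use $|w|\lesssim M^2\lambda^*$ and the second bound in (4.3). Altogether, uniformly in $f$,
$$|\bar G\xi w(0)|\lesssim M^{-\beta}\lambda^*+M^4r^{-\beta}\max_{|y-z|>3K}\lambda(y)\lambda(z),$$
with $y,z\in B(0,3\delta^{-1})$. Maxima of $\lambda$ over unit squares at distance greater than $K$ are independent. By (4.4), the last maximum has $L^{20p}$ norm $\tilde O(\sigma^2)$. Since $\theta\bar G\bar Q$ is deterministic, centring costs at most a factor two.

*The bound on $\kappa$.* A deterministic convolution of mass $c$ acts inside $\langle\cdot,\cdot\rangle$ as multiplication by $c$. Also $Q_M-I=(Q-I)G$. So the function $\kappa$ for $Q_M$ equals
$$\langle\theta GV^1,\xi G\Theta_w\theta GV^1\rangle=\theta\bar G^2\kappa(w)+\tilde O(M^{30}\bar\delta^4),$$
where $\kappa(w)=\langle V^1,\xi\Theta_wV^1\rangle$. We used $G=\bar G+\rho\bar G\xi G$ and the crude bound. By locality, $\kappa$ is supported in $B(0,CK)$. It has integral zero, since $\xi1=0$. Hence $|\bar Q^k\kappa|\lesssim\|\kappa\|_\infty(k+1)^{-3/2}$. Sum this against $\theta(k+1)\rho^k$.

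*The bounds on the response.* Replacing $G$ by $\bar G$ in $\dot Q_M$ costs $\tilde O(M^3r^{-2\beta}\lambda^*(j_L+\dot\lambda^*))$, where $\dot\lambda^*$ is the corresponding maximum of $\dot\lambda$. Since $\dot\lambda^*\le C$,
$$\|\lambda^*\dot\lambda^*\|_p\lesssim\delta^{1/2}\dot\sigma+\mathbb P(\lambda^*>\delta^{1/2})^{1/p}\le\delta^{1/2}\dot\sigma+\delta^6 .$$
The cost is therefore $\tilde O(M^3\bar\chi\delta^{1-2a^2})$ in $L^p$. What remains is $M^{-1}\theta\bar G(J+\dot\xi)\bar G$. Apply (4.7) to $J$ and Lemma 4.4 to $\dot\xi$. ∎

### 4.4 The critical terms

**Proposition 4.6.** *With $c_L=(\log2)/(4\pi D_L^2)$,*
$$g_{2ML}-g_{ML}=-c_Lg_L^2+\tilde O\big(M^{-1}(\|\kappa_L\|_\infty+\bar\delta^4)+M^{30}\bar\delta^5\big),$$
$$\chi_{2ML}-\chi_{ML}=-c_Lg_L\chi_L+\bar\chi\delta^{-a/2}\,\tilde O\big(M^{-1}\bar\delta^2+M^{30}\bar\delta^3\big),$$
$$D_{2ML}-D_{ML}=\tilde O\big(M^{-1}\bar\delta^2+M^{30}\bar\delta^3\big).$$
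*The ratios $g_{ML}/g_L$, $\chi_{ML}/\chi_L$ and $D_{ML}/D_L$ are $1+O(\delta^{1/2})$.*

*Proof.* We have $0\le\rho_{2M}^n-\rho_M^n\le\min(1,nM^{-2})$. Put
$$e_{kl}=(k+l+1)^{-5/2}+(k+1)^{-3/2}(l+1)^{-3/2}.$$
When $M$ is doubled,
$$\begin{gathered}\sum_k\frac{\rho^{k+1}}{(k+1)^{3/2}}\ \text{ and }\ \sum_{k,l}\rho^{k+l+2}e_{kl}\ \text{ increase by }O(M^{-1}),\\ \sum_{k,l}\frac{\rho^{k+l+2}}{(k+l+1)^2}\ \text{ increases by }\log4+O(M^{-1}).\end{gathered}\tag{4.8}$$
Below, $g,\chi,\kappa$ denote the quantities for $Q$. We omit the errors $\delta^{10}$ from Lemma 4.2.

*Disorder.* Since $G=\bar G(I+\rho\xi G)$, the number $g_{ML}=\langle\theta GV^1,\theta GV^1\rangle$ is the bracket of $V^1+\rho\xi GV^1$ with itself. Expanding twice more,
$$g_{ML}=g+2\sum_k\rho^{k+1}\bar Q^k\kappa(0)+\sum_{k,l}\rho^{k+l+2}(I_{kl}+2I'_{kl})+\tilde O(M^{30}\bar\delta^5),$$
$$I_{kl}=\langle\xi\bar Q^kV^1,\xi\bar Q^lV^1\rangle,\qquad I'_{kl}=\langle V^1,\xi\bar Q^k\xi\bar Q^lV^1\rangle.$$

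Split each fourth moment into its cumulant and its pairings. The cumulant vanishes unless the four sites lie within $CK$ of one another. By (4.7), it contributes $\tilde O(\bar\delta^4(k+1)^{-3/2}(l+1)^{-3/2})$.

For the pairings put $\xi_\zeta(x)=\sum_y\xi(x,y)e^{i\zeta\cdot(y-x)}$. In $I_{kl}$ the covariance removes one pairing. By Parseval's identity the other two give
$$\int\hat Q^{k+l}\Big(\langle\xi_\zeta,\xi_{-\zeta}\rangle_\zeta\langle V^1,V^1\rangle_{-\zeta}+\langle\xi_\zeta,V^1\rangle_\zeta^2\Big).$$

In $I'_{kl}$, pairing the first $V^1$ with a factor $\xi$ turns that factor into a convolution of mass zero, with symbol $\langle\xi_\zeta,V^1\rangle$. For the first $\xi$, this convolution acts on a constant and gives zero. Pairing the first $V^1$ with the last gives a constant, which $\xi$ annihilates. The remaining pairing is
$$\int\hat Q^{k+l}\langle\xi_\zeta,V^1\rangle\langle\xi_\zeta,V^1\rangle_\zeta.$$

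We have $\xi_\zeta=i\zeta\cdot V+\tilde O(r^{-\beta}\lambda|\zeta|^2)$, and $\langle V^i,V^j\rangle=g\,1_{i=j}$ by symmetry. So the total multiplier of $\hat Q^{k+l}$ in $I_{kl}+2I'_{kl}$ is
$$g^2\big(|\zeta|^2-\zeta_1^2-2\zeta_1^2\big)+\tilde O(\bar\delta^4|\zeta|^3).$$
Symmetry allows us to replace $\zeta_1^2$ by $|\zeta|^2/2$. By (4.6), or by the crude bound when $k+l<k_1$,
$$I_{kl}+2I'_{kl}=-\frac{g^2}{8\pi D_L^2(k+l+1)^2}+\tilde O(\bar\delta^4e_{kl}).$$
Apply (4.8), recalling that $|\bar Q^k\kappa|\lesssim\|\kappa\|_\infty(k+1)^{-3/2}$.

*Mobility.* Let $\dot V$ be the first coordinate of the drift of $\dot\xi$. Differentiating $\theta GV^1$ in $F$ and taking means gives
$$\begin{aligned}\chi_{ML}&=\mathbb E\big[(I+\rho\xi G)(\chi+\dot V+\rho\dot QGV^1)\big]\\&=\chi+\rho\,\mathbb E\big[\xi G\dot V+\dot\xi GV^1\big]+\rho^2\,\mathbb E\big[\xi G\dot QGV^1\big].\end{aligned}$$
Put $s=\bar\chi\delta^{-a/2}$. By (H3), $J$ has size $\tilde O(s)$ and $\dot\xi$ has size $\tilde O(s\bar\delta)$. Replacing $G$ by $\bar G$, and $\dot Q$ by $J$ in the last term, costs $\tilde O(sM^{30}\bar\delta^3)$.

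By locality and (4.7), $\mathbb E[\xi\bar Q^k\dot V+\dot\xi\bar Q^kV^1]=\tilde O(s\bar\delta^2(k+1)^{-3/2})$. By reflection symmetry, $J$ has symbol $\hat J=i\chi\zeta_1+\tilde O(s|\zeta|^2)$. Hence
$$\mathbb E[\xi\bar Q^kJ\bar Q^lV^1]=\int\hat Q^{k+l}\hat J\,\langle\xi_\zeta,V^1\rangle_\zeta=-\frac{g\chi}{8\pi D_L^2(k+l+1)^2}+\tilde O(s\bar\delta^2e_{kl}).$$
Apply (4.8) again.

*Diffusivity.* Let $\phi(x)=|x|^2$. Then $4D_{ML}=\theta\,\mathbb EG(Q-I)\phi(0)=4D_L+\theta\,\mathbb EG\xi\phi(0)$. The kernel $\mathbb E[\xi\bar Q^k\xi]$ is an even convolution of mass zero, so it maps $\phi$ to a constant $s_k$. By locality and (4.7), $|s_k|\lesssim\bar\delta^2(k+1)^{-3/2}$. Thus
$$4(D_{ML}-D_L)=\sum_k\rho^{k+1}s_k+\tilde O(M^{30}\bar\delta^3),$$
and (4.8) applies. The statement about ratios follows from the three expansions and the crude bound. ∎

### 4.5 Proof of Theorem 4.1

We use induction on the scale $L'$, and prove at the same time that all scales in $[\ell_0,L']$ are $\eta$-Brownian. In this proof $o(1)$ refers to $\varepsilon\to0$, uniformly in the scale.

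*The first scale.* At $L_0$, expansion in $\varepsilon$ gives
$$\lambda,\dot\lambda=O(\varepsilon),\quad\kappa=O(\varepsilon^3),\quad j=O(1),\quad D,\ \chi,\ g/g_0=1+O(\varepsilon).$$
These imply (H1)–(H4), since $\delta_{L_0}\asymp\varepsilon$.

*The Brownian property.* Scales $\ell\in[\ell_0,\varepsilon^{-1/2}]$ are surely $\eta$-Brownian. This follows from the martingale functional central limit theorem, since the rescaled drift is $O(\varepsilon\ell)$.

For $L'>\varepsilon^{-1/2}$, write $L'=ML$ with $M\asymp\delta^{-1/4}$. By (3.2) and (4.4) at scale $L$, the following holds with probability $1-\delta^{10}$ for all $|x|\le\delta^{-1}$:

- the law $R^\circ(x,\cdot)$ has mean displacement $O(\delta^{1/2})$ and covariance $2D_LI+O(\delta^{1/2})$;
- its stopping time is $T_L$, except with probability $\delta^{200}$.

Observe the walk at Poisson times with mean gap $L^2$. Over $M^2/\eta$ steps, in units of $L'$, the total drift is $O(M\delta^{1/2})$ and each step stays within distance $K/M$. The same limit theorem, with the law of large numbers for the times, shows that $L'$ is $\eta$-Brownian. So (3.2) holds at $L'$.

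*Proof of (H1)–(H3).* Take a scale $M_1\asymp\delta_{L'}^{-a^2}$, and apply Proposition 4.5 with $L=\max(L_0,L'/M_1)$. We have $\delta_L/\delta_{L'}=1+o(1)$. If $L'=M_1L$, each term carried over from scale $L$ gains at least $M_1^{-\beta/16}$, which beats $K^C$. The other terms are smaller than required by at least a factor $\delta^\beta$. If $L=L_0$, use the stronger initial bounds instead.

*Proof of (H4).* For $L'\le\varepsilon^{-2a}$, use the last statement of Proposition 4.6 with $L=L_0$. Otherwise write $L'=2\ell$, and apply that proposition with $ML=\ell$ and $M\asymp\delta^{-a}$. Together with (H2), it gives
$$D_{2\ell}-D_\ell=O(\delta^{2+a/2}),$$
$$\frac1{g_{2\ell}}-\frac1{g_\ell}=\frac{\log2}{4\pi D_\ell^2}+O\big(\delta^{a/4}+\delta^{-3/2}\ell^{-1/2}\big),$$
$$\log\frac{\chi_{2\ell}}{g_{2\ell}}-\log\frac{\chi_\ell}{g_\ell}=O\big(\delta^{2+a/4}+\delta^{1/2}\ell^{-1/2}\big).$$
Over all scales, $\sum_\ell\delta_\ell^{2+a/4}=o(1)$ and $\sum_\ell\delta_\ell^{-3/2}\ell^{-1/2}=o(1/g_0)$. Summing the three relations shows that the numbers in (H4) are $1+o(1)$. This closes the induction. For fixed $\varepsilon$, summing to infinity gives (4.2), and the limits of $D$ and $\mu g_0$ follow. ∎

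## 5 Convergence proofs

From now on $\varepsilon$ is fixed. All scales in a given argument lie within a fixed power of $\delta$ of one another, so they share the same $\delta$ up to a factor $1+o(1)$.

We say that a statement holds *typically* if it fails with probability at most $\delta^{100A}$. Since $K^{-p}=\delta^{1000A}$, an $L^p$ bound $\tilde O(s)$ holds typically as a pointwise bound, simultaneously at $\delta^{-100A}$ places.

We lift the torus to a periodic environment. The quantities $\Lambda_\ell,\lambda,\dot\lambda$ and the probability of leaving $B(x,K/2)$ depend on regions smaller than the period. Their bounds therefore hold typically over the whole torus, at the scales used below. For a kernel, $\|\cdot\|$ denotes the largest row norm.

### 5.1 Proof of Theorem 2.1

Primes denote the walk with the directional preference. Here $\delta^2\asymp\bar\chi\asymp1/\log(1/h)$. Choose scales $L_1$ and $M$ with $hL_1\asymp\delta^{12}$ and $M\asymp\delta^{-a}$. Put $L_{i+1}=ML_i$ and $s_i=hL_i$, and stop at the first $i$ with $s_i>\delta^{1/4}$. The number of steps is bounded.

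Throughout this proof, $\Pi$ is the average belonging to $L_1$. Put $\Delta_i=(R'_{L_i}-R_{L_i})\Pi$. We claim that typically, in units of $L_i$ and uniformly in space,
$$\|\Delta_i\|\lesssim\delta^{-2a^2}s_i,\qquad V'_{L_i}-V_{L_i}=s_i\big(\mu\tau b+o(1)\big).\tag{5.1}$$
We also claim that the primed walk stays within distance $\tilde O(1)$ up to time $T_{L_i}$, except with probability $\tilde O(\delta^{100}M^{2i})$. This probability is at most $\delta^{70}$, and by the Markov property longer journeys are geometrically less likely. We omit the resulting errors.

For $i=1$ we have $FL_1\le C\delta^{10}$. The displacement bound follows from Cauchy–Schwarz and the likelihood ratio. Freezing $b$ at the starting point and using (4.1) gives
$$R'_{L_1}-R_{L_1}=FL_1\big(b_1\dot R^{(1)}_{L_1}+b_2\dot R^{(2)}_{L_1}\big)+O(\delta^{19}),$$
where $\dot R^{(k)}$ is the response in direction $e_k$. Its mean drift is $\chi_{L_1}e_k$. So (H3), (4.4) and (4.2) give (5.1).

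For the inductive step, first note that $\|(I-\Pi)R'_{L_i}\|\le\delta^{100}$. Indeed, by (3.1), $R'_{L_i}$ is $R'_\ell$ times a Markov kernel, with $\ell\asymp\sqrt r\,L_1$. We have $\|R'_\ell-R_\ell\|\le CF\ell$, and the rows of $R_\ell$ are Hölder continuous.

Put $R=R_{L_i}$, $R'=R'_{L_i}$, $\mathcal G=(I-\rho R)^{-1}$ and $\mathcal G'=(I-\rho R')^{-1}$. By (3.1), up to negligible errors,
$$\Delta_{i+1}=\theta\mathcal G(R'-R)\mathcal G'\Pi=\theta\mathcal G\,\Delta_i\,(I-\rho R'\Pi)^{-1}.$$
By (H1) and (5.1), $R'\Pi$ is within $\delta^{1/5}$ of the convolution $\mathbb ER^\circ_{L_i}\Pi$. The proof of Lemma 4.3 applies to this convolution. So (4.7) gives
$$\|\Delta_{i+1}\|\lesssim(M+M^4\delta^{1/5})\|\Delta_i\|.$$

For the drift,
$$V'_{L_{i+1}}-V_{L_{i+1}}=M\theta\mathcal G\big[V'_{L_i}-V_{L_i}+\rho(R'-R)\mathcal G'V'_{L_i}\big].$$
We may insert $\Pi$ after $R'-R$, and $|V'_{L_i}|\le C\delta^{1/4}$. So the last term in the bracket is $\tilde O(\|\Delta_i\|M^2\delta^{1/4})=o(s_i)$. The Markov kernel $\theta\mathcal G$ moves a macroscopic distance $o(1)$, so it changes $b$ by $o(1)$. This proves (5.1) for $i+1$. Azuma's inequality over at most $KM^2$ steps, each of size $\tilde O(1)$ and drift at most $1/M$, gives the displacement bound.

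At the last scale $L$, with $s=hL$, we have $|V_L|\le\delta^{1/2}=o(s)$. Hence $R'_L$ has drift $s(\mu\tau b+o(1))$ and covariance $2DI+o(1)$. The coarse-grained operator is therefore pointwise consistent. For smooth $\phi$,
$$s^{-2}(R'_L-I)\phi\to D\Delta\phi+\mu\tau\,b\cdot\nabla\phi\quad\text{uniformly.}$$
The PageRank equation reads $u_h\mathcal L'=\gamma^{-1}h^2(u_h-v)$. Multiplying by $L^2R'_L$ gives
$$u_h(R'_L-I)=\gamma^{-1}s^2(u_h-v)R'_L.\tag{5.2}$$
Along typical environments, every weak limit of the measures $u_h$ thus solves (2.1) in the sense of distributions. That solution is unique. ∎

### 5.2 Proof of Theorem 2.3

Choose a scale $L$ such that the torus has side $M=1/(hL)\asymp\delta^{-a}$ in units of $L$. In this proof $\theta=\gamma^{-1}M^{-2}$, and $L^1$ norms are normalized by area. By (5.2), $u_h=(\theta v+\rho u_h)R_L$. As in Lemma 4.2, $\tilde u=u_h\Pi$ typically satisfies
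$$\tilde u=(\theta v+\rho\tilde u)Q+O(\delta^{90})\quad\text{in }L^1.$$

Let $\bar u=(\theta v+\rho\bar u)\bar Q$ have the same mass, and put $\bar w=\theta v+\rho\bar u$. Then $\bar w$ is a convolution of $v$ with a probability measure. It is therefore uniformly Lipschitz on $\mathbb T^2$, and its Fourier coefficients show that $\bar w\to u$ uniformly.

By Lemma 4.3, the density of $\bar Q^k$ is within $1/2$ of the uniform density for some $k\le CM^2$. So $(I-\rho\bar Q)^{-1}$ has norm $O(M^2)$ on measures of mass zero. Using this twice,
$$\|\tilde u-\bar u\|_{L^1}\lesssim M^2\bar\delta,\qquad\tilde u-\bar u=\bar w\,\xi(I-\rho\bar Q)^{-1}+\tilde O(M^4\bar\delta^2).\tag{5.3}$$

Test against $\phi=e^{i\zeta\cdot x}$, where $\zeta=2\pi k/M$ and $k\in\mathbb Z^2\setminus\{0\}$. We have $\xi\phi=\phi\,\xi_\zeta$. By (4.5), replacing $\xi_\zeta$ by $i\zeta\cdot V$ costs $\tilde O(\bar\delta/M)$. Up to an error $o(\delta)$ in $L^1(\mathbb P)$, the tested quantity is
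$$\frac{2\pi i\,(1+o(1))}{\gamma^{-1}+4\pi^2D|k|^2}\cdot\frac1M\int\bar w\,\phi\ k\cdot V\,dx,$$
with a deterministic $o(1)$. This is centred, so we may replace $\bar u$ by $\mathbb Eu_h$.

Cut the torus into squares of side $\sqrt M$ separated by corridors of width $2K$. Since $K^C\sigma/\sqrt{g_L}\le M^{1/100}$, the corridors are negligible by (4.5), and the squares satisfy Lyapunov's condition. Hence
$$g_L^{-1/2}M^{-1}\int\bar w\phi V\ \Longrightarrow\ \int_{\mathbb T^2}u\phi\,\mathcal W,$$
jointly in $k$. By (4.2), $g_L\log(1/h)\to4\pi D^2$. Since $-\mathcal W$ has the law of $\mathcal W$, this proves the theorem. ∎

### 5.3 PageRank at a single vertex

On $\mathbb Z^2$, let $m_L(z)=\sum_xR_L(x,z)$ be PageRank with uniform teleportation. Then $\mathbb Em_L=1$ and $m_L\ge(1+4L^2)^{-1}$. The function $f_z(y)=L^2R_L(y,z)/m_L(z)$ is a probability density in units of $L$. By (3.1),
$$\varrho_M(z):=\frac{m_{ML}(z)}{m_L(z)}=\int(\theta+\rho\,m_{ML})f_z.\tag{5.4}$$
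Although $m_L$ is rough, we will see that this ratio is regular.

**Lemma 5.1.** *Typically, for all $|z|\le2$:*

1. $\sup_xR_L(x,B(z,s))\lesssim s^{3/2}$ *for* $1/L\le s\le1$;
2. $f_z(y)\lesssim\max(|y-z|,1/L)^{-\nu}e^{-|y|/K}$ *for all* $y$;
3. *if $|z|\le2r$, then $f_z/f_0=1+O(\delta^{15})$ outside $B(0,\delta^{20})$.*

*Proof.* We use nested squares $S_0\supset\cdots\supset S_k$ as in Step 3 of Proposition 3.2. By (3.4) and a union bound, typically $\prod_iN(S_i)$ and $t(S_k)$ are $\tilde O(M_0^{4k/q})$ for all chains in a given $S_0$. Squares of bounded lattice size are handled by ellipticity.

(1) Take $S_0$ of side about $K$. Counting excursions, the expected time in $S_k$ before leaving $9S_0$ is at most $t(S_k)\prod_iN(S_i)$ times the number of sites of $S_k$. Each passage from $S_k$ out of $9S_0$ is completed before $T_L$ with probability at most $1/2$. This proves (1).

(2) Away from $z$ we have $f_z=L^2\mathcal Lf_z$, and $f_z$ vanishes at infinity. So $f_z$ increases along some path from $y$ to $z$. Take $S_0\ni z$ of side about $1/K$, and let $S_k\ni z$ be the first square with $y\notin9S_k$.

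From any site of $S_0$, the walk reaches $5S_k$ before leaving $9S_0$ with probability at least $\prod_iN(S_i)^{-1}$. It can then be led along a fixed self-crossing chain of smaller squares around $S_k$, inside $9S_k$, and this forces it to meet the path. By (3.3), the cost of that chain is also typically $\tilde O(M_0^{4k/q})$. So the path is hit before the exit time $\mathsf t$ from $9S_0$ with probability $P\gtrsim M_0^{-8k/q}$.

Typically $\sup_xE_x\mathsf t\le L^2/2$, so $E_xe^{\mathsf t/L^2}\le2$ by Khasminskii's lemma. Optional stopping and Cauchy–Schwarz give $f_z\ge\frac12P^2f_z(y)$ on $S_0$. As $\int f_z=1$, we get $f_z(y)\lesssim P^{-2}$. For $|y|>K$, stop the walk on hitting $B(z,1)$ and use (3.2).

(3) Use lattice units. Suppose that $(0,\ell)$ is circled and $\ell\le L$. Let $w$ vanish at infinity, solve $w=L^2\mathcal Lw$ outside $B(0,\ell)$, and be nonnegative outside $B(0,\ell/2)$. The same path argument gives the Harnack inequality $\max_\partial w\le C\min_\partial w$.

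Take scales $\ell_i$ of ratio $8$ between $8rL$ and $\delta^{20}L/4$. Let $[a_i,b_i]$ be the range of $f_z/f_0$ on $\{|y|\ge3\ell_i\}$. By the maximum principle, both endpoints are attained on the circle $\partial$. At a circled scale, $b_i\le Ca_i$. Applying the Harnack inequality to $f_z-a_{i-1}f_0$ and to $f_0$ also gives $b_i-a_{i-1}\le C(a_i-a_{i-1})$, so
$$b_i-a_i\le(1-1/C)(b_{i-1}-a_{i-1}).$$
Typically half of these scales are circled. For $A$ large, $f_z/f_0$ is therefore constant up to a factor $1+\delta^{20}$ outside the ball. By (2), both densities have mass $1-O(\delta^{20})$ there, which identifies the constant. ∎

For $k\ge k_1$ put
$$\Xi_k(z)=\int\sum_w\xi(x,w)\mathsf p_k(z-w)\,dx,\qquad\Gamma_M=\sum_{k\ge k_1}\rho_M^{k+1}\Xi_k(0).$$
By (4.5), $\|\Xi_k(0)\|_p\lesssim\sigma/k$. For $|z|\lesssim1$ it also gives $\|\Xi_k(z)-\Xi_k(0)\|_p\lesssim\sigma k^{-3/2}$.

**Lemma 5.2.** *For a scale $M\le C\delta^{-a}$, typically:*

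1. $\varrho_M(z)=1+\tilde O(M^{30}\bar\delta)$ *for* $|z|\le2$;
2. $\varrho_M(z)=\varrho_M(0)+O(\delta^{10})$ *for* $|z|\le2r$;
3. $m_L\Pi(0)=1+\tilde O(\bar\delta)$;
4. $\log\big(\varrho_{2M}(0)/\varrho_M(0)\big)=\Gamma_{2M}-\Gamma_M+\tilde O(\bar\delta/M)$.

*Proof.* By Lemma 5.1(1) and (3.2), $\int_{B(z,s)}m_{ML}\lesssim M^2s^{3/2}$. With Lemma 5.1(2), this shows that $B(z,2\delta^{20})$ contributes $O(\delta^{20})$ to (5.4). So does the region $|y|>K^2$.

Multiply $f_z$ by a Lipschitz cutoff that vanishes on $B(z,\delta^{20}/2)$ and outside $B(0,2K^2)$, and equals one away from those two regions. Call the result $f_z^\flat$. Then $f_z^\flat\lesssim1$. The bound on $\Lambda_\ell$ at a scale $\ell\asymp\delta^{20}L$ gives $|\Pi f_z^\flat-f_z^\flat|\le\delta^{50}$. By Lemma 4.2,
$$\varrho_M(z)=\int\theta Gf_z^\flat+O(\delta^{10})=1+\rho\int\xi\bar Gf_z^\flat+\tilde O(M^{30}\bar\delta^2).\tag{5.5}$$
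This gives (1). Statement (2) follows from (5.4) and Lemma 5.1(3).

For (3), apply (1) with $M=2$ at the $O(\log(1/\delta))$ scales between $\ell\in[rL,2rL)$ and $L$. This gives $m_L\Pi(0)=(1+\tilde O(\bar\delta))\,m_\ell\Pi(0)$. At scale $\ell$, the last factor is an average over a square of side comparable to one. Bound its indicator above and below by the smoothed indicators of a slightly larger and a slightly smaller square. Then (4.3) shows that the average is $1+\tilde O(\bar\delta)$.

For (4), subtract (5.5) for $M$ from (5.5) for $2M$. The terms with $k<k_1$ contribute $\tilde O(\bar\delta M^{-2})$. For the others,
$$\int\xi\bar Q^kf_0^\flat=\int f_0^\flat\,\Xi_k=\Xi_k(0)+\tilde O(\sigma k^{-3/2}+\delta^{10}).$$
Apply (4.8). Passing to logarithms costs $\tilde O(M^{60}\bar\delta^2)$. ∎

Put $S_n=\log m_{2^n}(0)$ and $Z_n=S_{n+1}-S_n$. At scale $2^n$ we have $\delta\asymp n^{-1/2}$.

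**Lemma 5.3.** *Let $C\log n\le n-n'\le C'\log n$, with $C$ large, and put $\Sigma=S_n-S_{n'}$. Then, for some $c>0$,*
$$\mathbb E[Z_n^2+2\Sigma Z_n]=\frac2n+O(n^{-1-c}),\qquad\mathbb EZ_n=-\frac1n+O(n^{-1-c}).$$

*Proof.* Let $M\asymp\delta^{-a}$ be a power of four, and $L=2^n/M$. Put $Y=\Gamma_{2M}-\Gamma_M$ and $U_M=m_{ML}\Pi(0)-1$. All variables below have $L^8$ norm at most $\delta^{-3A}$, so atypical events do not affect the expectations. By Lemma 5.2, the variables $Z_n,\Sigma,U_M$ are $\tilde O(\bar\delta)$, and $Z_n=Y+\tilde O(\bar\delta/M)$.

Parseval's identity and (4.6) give
$$\mathbb E\,\Xi_k(0)\Xi_l(0)=\int\hat Q^{k+l}\langle\xi_\zeta,\xi_{-\zeta}\rangle_\zeta=\frac{g_L}{4\pi D_L^2(k+l+1)^2}+\tilde O(\bar\delta^2e_{kl}).$$
By (4.8) and (4.2),
$$\mathbb E[Y^2+2Y\Gamma_M]=\mathbb E\Gamma_{2M}^2-\mathbb E\Gamma_M^2=\frac{g_L\log4}{4\pi D_L^2}+\tilde O(\bar\delta^2/M)=\frac2n+O(n^{-1-c}).\tag{5.6}$$

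Call a variable *inner* if, in $L^2$, it is $\tilde O(\bar\delta)$ and lies within $\tilde O(\bar\delta M^{-1/4})$ of a function of $\omega$ in $B(0,M^{3/4})$. In $Y$, the kernel $\xi$ acts on a function with gradient $O(1/M)$. By (4.5), the conditional mean of $Y$ given that ball is $\tilde O(\bar\delta M^{-1/4})$. So $\mathbb E[YW]=O(n^{-1-c})$ for every inner $W$.

The variable $\Gamma_{\sqrt M}$ is inner, by Lemma 4.3 and (4.5). Next, $m_\ell(0)$ is a sum over paths ending at $0$. By stationarity and (3.2),
$$\text{paths of lattice diameter greater than }s\ell\text{ contribute at most }Ce^{-cs}\text{ to }\mathbb Em_\ell(0).\tag{5.7}$$
Hence $U_{\sqrt M}$ is inner. So is each $Z_i$ with $2^{n'}\le2^i<\sqrt M\,L$. Indeed, by Lemma 5.2(2)–(3), it is within $O(\delta^{10})$ of the logarithm of a ratio of two such averages, both close to one.

Summing Lemma 5.2(4) over the ratios from $\sqrt M$ to $M$ now shows that $\Sigma-\Gamma_M$ and $U_M-\Gamma_M$ are inner. With (5.6), this gives the first claim, and the same formula with $U_M$ in place of $\Sigma$.

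Finally, Lemma 5.2(2) gives $1+U_{2M}=(1+U_M)e^{Z_n}+O(\delta^{10})$ typically. Since $\mathbb EU_M=\mathbb EU_{2M}=0$, we get
$$\mathbb E\big[Z_n+\tfrac12Z_n^2+U_MZ_n\big]=\tilde O(\bar\delta^3).$$
This gives the second claim. ∎

*Proof of Theorem 2.5.* We begin with a decorrelation estimate, in lattice units. Let $\Phi$ be a stationary field with $\|\Phi(0)\|_2\le1$ and $\|\Phi(z)-\Phi(0)\|_2\le\delta^8$ for $|z|\le s$. Then
$$\big\|\mathbb E[\Phi(0)\mid\omega\text{ in }B(0,\delta^8s)]-\mathbb E\Phi(0)\big\|_2\le C\delta^8.\tag{5.8}$$
Indeed, $B(0,s)$ contains $c\delta^{-16}$ disjoint translates of the small ball. The centred conditional means of $\Phi(0)$ given these balls are projections onto orthogonal subspaces, so one of them has norm at most $C\delta^8$. Translate that ball to the origin.

Choose $n''<n'<n$, with gaps $\lceil C\log n\rceil$, such that $n^22^{n'}\le\delta^8r2^n$ and $n^22^{n''}\le\delta^8r2^{n'}$. By (5.7) and the lower bound on $m_L$, the variable $S_{n'}$ is determined, up to a negligible error, by $\omega$ in $B(0,n^22^{n'})$. The same holds for $n''$. By Lemma 5.2(2), estimate (5.8) applies to $Z_n$ with $s=r2^n$, and to $Z_n^2+2\Sigma Z_n$ with $s=r2^{n'}$.

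Let $\varphi_n(t)=\mathbb Ee^{itS_n}$, with $|t|\le1$. Taylor's formula and Lemma 5.3 give
$$\begin{aligned}\varphi_{n+1}-\varphi_n&=it\,\mathbb E\big[e^{itS_{n'}}Z_n\big]-\tfrac{t^2}2\,\mathbb E\big[e^{itS_{n''}}(Z_n^2+2\Sigma Z_n)\big]+\tilde O(\bar\delta^3)\\&=-\frac{it+t^2}n\,\varphi_n+O(n^{-1-c}).\end{aligned}$$
Here we used $\varphi_{n'},\varphi_{n''}=\varphi_n+\tilde O(\bar\delta)$.

Write $\varphi_{n+1}=e^{-(it+t^2)/n}\varphi_n+\epsilon_n(t)$. Then $|\epsilon_n(t)|\le Cn^{-1-c}$, and each $\epsilon_n(t)$ tends to $0$ with $t$. Hence
$$\sup_n\big|\varphi_n(t)-e^{-(it+t^2)\log n}\big|\to0\quad\text{as }t\to0.$$
Taking $t$ proportional to $(\log n)^{-1/2}$ yields
$$\frac{S_n+\log n}{\sqrt{2\log n}}\ \Longrightarrow\ \mathcal N(0,1).\tag{5.9}$$

Now return to the torus, with $L,M,\theta$ as in Section 5.2 and the origin at $x_h$. Let $m_L^{\rm per}$ and $f_0$ refer to the periodic environment. Then
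$$u_h(0)=m_L^{\rm per}(0)\int(\theta v+\rho u_h)f_0.$$
Parts (1) and (2) of Lemma 5.1 hold there, since their proofs use only local events and displacement bounds. As in Lemma 5.2, we may replace $f_0$ by $f_0^\flat$ and $u_h$ by $\tilde u$. By (5.3), the integral is $u(x_h)+o(1)$, which is bounded above and away from zero.

Couple the periodic environment with the one on $\mathbb Z^2$ on a period cell centred at the origin. By (5.7), $\mathbb E|m_L^{\rm per}(0)-m_L(0)|\le Ce^{-cM}$. By (5.9), $m_L(0)\ge\delta^3$ with probability tending to one. So $\log u_h(0)-\log m_L(0)$ is bounded in probability, and (5.9) completes the proof. ∎

*Proof of Corollary 2.6.* An invariant density gives a stationary field $w\ge0$ with $\mathbb Ew=1$ and $w=wR_L$ for all $L$. For any $k$,
$$w\le k\,m_L+(w-k)_+R_L,\qquad\text{so}\qquad\mathbb E(w-k\,m_L)_+\le\mathbb E(w-k)_+.$$
By (5.9), $m_L(0)\to0$ in probability. Letting $L\to\infty$ and then $k\to\infty$ gives $\mathbb Ew=0$, a contradiction. ∎

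## 6 Conclusion

On a planar directed graph of bounded degree, PageRank has a continuum limit only after local averaging. The effective disorder and the mobility both decay like $1/\log L$. This decay screens the advection term, fixes the size of the fluctuations, and makes individual scores log-normal. The asymptotic regime begins when $\log L$ is large compared with $1/g_0$, and Theorem 4.1 also describes the scales before it.

Our proofs need small disorder, the symmetries of the square, and nearest-neighbour edges. They do not cover random point clouds. Theorem 2.1 gives the response to a force $F$ over the time on which drift and diffusion balance. We have not proved the corresponding prediction, a speed of order $F/\log(1/F)$, for infinite time at fixed $F$.
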